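# Undecidability of K-Semistability for Polarized Toric Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Semistability Problem asks, given a polarized projective manifold, whether all of its test configurations have non-negative Donaldson–Futaki invariant. Finite criteria are known for toric Fano manifolds and for toric surfaces. For general toric manifolds, the stability margin can be approximated.

We show that the problem is undecidable. More precisely, there is one smooth projective toric variety whose K-semistable ample line bundles form a $\Pi^0_1$-complete set. As a consequence, there is no computable bound on the number of affine pieces that a destabilizing convex function needs.

## 1 Introduction

K-stability, due to G. Tian [13] and Donaldson [4], is the algebraic condition behind the existence of canonical Kähler metrics on a polarized manifold $(X,L)$. Every degeneration of $(X,L)$, or *test configuration*, has a rational Donaldson–Futaki invariant. The pair is *K-semistable* if none of these invariants is negative, and *K-unstable* otherwise.

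This definition ranges over degenerations in projective spaces of unbounded dimension, so it is not clear that it can be checked. Donaldson [5] singled out this difficulty. Delcroix [3] proposed to overcome it by bounding the number of components of the relevant degenerations, and G. Tian and Zhang [15] recently asked for a computable criterion for K-(poly)stability. We study the most basic decision problem of this kind:

> **Semistability Problem.** Given $(X,L)$, is it K-semistable?

This differs from deciding polystability, which also involves the degenerations of invariant zero.

For toric manifolds, Donaldson [4] turned the question into a linear inequality, to be checked for all convex functions on a polytope. One obtains a finite test by restricting the polarization: for $L=-K_X$ it suffices to compute a barycentre, by Wang and Zhu [17]. One can also restrict the dimension: on surfaces, convex functions with two affine pieces suffice, by Donaldson [4] and Wang and Zhou [16].

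In general, C. Tian [14, Theorem 3.1] gives linear programs that approximate the stability margin of a polytope. They find its sign unless the margin is zero, a case that is left undecided there.

| Toric manifold | Polarization | Semistability Problem |
|---|---|---|
| Fano | anticanonical | decidable [17] |
| surface | any | decidable [4, 16] |
| any | promised to have non-zero margin | decidable [14] |
| **one fixed manifold** | **any** | **undecidable** |

### Contributions

We prove that the Semistability Problem is undecidable, even when the manifold is fixed and toric and only the polarization varies (Theorem 3). Section 3 encodes Hilbert's tenth problem as an inequality for convex functions. After an arithmetic interlude in Section 4, Section 5 realizes this inequality by a smooth polytope and derives some consequences.

Several ingredients have precedents. Cutting a polytope into pieces with vanishing moments goes back to Donaldson [4] and Székelyhidi [12]. Facets of small lattice measure already appear in the unstable surfaces of [4]. The function of Lemma 5 is computed by a weighted automaton in the sense of Culik and Karhumäki [2]. As in time-bounded reductions for timed games [6], a fixed contraction at each step keeps an unbounded computation within fixed bounds.

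## 2 Definitions

We work over $\mathbb C$. We write $\|\cdot\|$ for the maximum norm, $B(z,\rho)$ for its closed balls, and $|\cdot|_1$ for the $\ell^1$ norm. PL stands for piecewise affine with finitely many pieces.

Consider a test configuration of $(X,L)$ in the sense of [4]. Let $d_k$ and $w_k$ be the dimension and total weight of the degree-$k$ sections on its central fibre. Its **Donaldson–Futaki invariant** $\mathrm{DF}$ is defined by
$$\frac{w_k}{kd_k}=F_0-\frac{\mathrm{DF}}k+O(k^{-2}).$$
The pair is **K-semistable** if $\mathrm{DF}\ge0$ for all test configurations. This is unchanged when $L$ is replaced by a power, so it makes sense for ample $\mathbb Q$-line bundles.

Let $P\subset\mathbb R^d$ be a full-dimensional rational polytope. A face is **smooth** if the primitive normals of the facets containing it form part of a basis of $\mathbb Z^d$. The polytope is **Delzant** if all its faces are smooth. In that case its normal fan defines a smooth projective toric variety $X$, and its support numbers define an ample $\mathbb Q$-line bundle $L$. These numbers are the input of our problem.

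On a facet with primitive normal $u$, let $\sigma$ be Euclidean area divided by the Euclidean length of $u$. **Donaldson's functional** is
$$\mathcal L_P(f)=\int_{\partial P}f\,d\sigma-\frac{\sigma(\partial P)}{\operatorname{vol}P}\int_Pf .$$

**Proposition 1.** *Let $P$ be Delzant. Then $(X,L)$ is K-semistable if and only if $\mathcal L_P(f)\ge0$ for every continuous convex function $f$ on $P$. It suffices to test rational PL convex functions.*

This follows from [4] and the equivariance theorem of [15]; see also [1]. We include a direct argument.

*Proof.* Rational PL convex functions are uniformly dense among continuous convex functions. Each one defines a test configuration whose invariant is a positive multiple of $\mathcal L_P(f)$ [4, Proposition 4.2.1]. So the inequality is necessary.

Conversely, take any test configuration. After scaling, it has exponent one, and $P$ is a lattice polytope with a unimodular triangulation [9]. We apply Witt Nyström's concave transform [18] for a torus-invariant flag, whose Okounkov body is $P$. It provides a continuous convex $f$ on $P$ with two properties:

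- the weights in degree $k$ can be indexed by $P_k=P\cap k^{-1}\mathbb Z^d$ so that the weight at $x$ is at most $-kf(x)$;
- $F_0$ is the mean of $-f$ over $P$.

Subdivide each unimodular simplex into $k^d$ simplices in the standard way. Linear interpolation overestimates $f$. In the integral of the interpolant over one large simplex, an interior point has coefficient $k^{-d}$, and a point interior to a facet has half of that. There are $O(k^{d-2})$ other points. Using this on $P$ and on its facets gives
$$\sum_{x\in P_k}f(x)\ge k^d\int_Pf+\frac{k^{d-1}}2\int_{\partial P}f\,d\sigma-O(k^{d-2}).$$
Since $d_k=k^d\operatorname{vol}P+\frac12k^{d-1}\sigma(\partial P)+O(k^{d-2})$, we obtain $\mathrm{DF}\ge\mathcal L_P(f)/(2\operatorname{vol}P)$. ∎

We call a polytope **symmetric** if it is invariant under negating the last coordinate. We need two standard ways of truncating polytopes.

**Lemma 2.**

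1. *Let $P$ be rational and symmetric. There are integral forms $u_i$ and rationals $e_i\ge0$, depending only on its normal fan, such that each $u_i$ attains its maximum on $P$ along a non-smooth face, and the following holds. For small $\eta>0$, adding the inequalities $u_i\le\max_Pu_i-\eta e_i$ gives a symmetric Delzant polytope, whose fan depends only on that of $P$.*
2. *Cutting a smooth vertex at small lattice depth $\varepsilon$ preserves smoothness. It decreases the volume by $\varepsilon^d/d!$ and the boundary measure by $(d-1)\varepsilon^{d-1}/(d-1)!$.*

*Proof.* For (1), apply functorial resolution [10, Theorem 3.36] to the toric variety of $P$. It is a sequence of blow-ups over the singular locus, equivariant for the torus and the reflection. The $e_i$ are the coefficients of an invariant exceptional divisor whose negative is relatively ample. For (2), compute in the standard orthant. ∎

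## 3 Undecidability

**Theorem 3.** *There is a smooth projective toric variety $X$ such that the set of ample line bundles $L$ for which $(X,L)$ is K-semistable is $\Pi^0_1$-complete. In particular, the Semistability Problem is undecidable.*

We reduce from Hilbert's tenth problem. By the Davis–Putnam–Robinson–Matiyasevich theorem [11], there is an integer polynomial $D(a,n_1,\dots,n_k)$ such that the set of $a\in\mathbb N$ for which $D(a,\cdot)$ has no zero in $\mathbb N^k$ is $\Pi^0_1$-complete.

Identify the rational polynomials in $n_1,\dots,n_k$ of degree at most $2\deg D$ with $\mathbb Q^r$, the first coordinate being the constant term. Call $\theta\in\mathbb Q^r$ **good** if it is non-negative on $\mathbb N^k$. A positive multiple of $D(a,\cdot)^2-1$ is good exactly when $D(a,\cdot)$ has no zero. Goodness is therefore $\Pi^0_1$-hard within every neighbourhood of $0$.

### 3.1 Overview of the reduction

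Our goal is the following statement.

**Proposition 4.** *There is a fan $\Sigma$ such that, from every sufficiently small $\theta\in\mathbb Q^r$, one can compute a rational Delzant polytope $P_\theta$ with normal fan $\Sigma$ and the following properties.*

- *If $\theta$ is good, then $\mathcal L_{P_\theta}(f)\ge0$ for all continuous convex $f$.*
- *If $\theta$ is not good, then $\mathcal L_{P_\theta}(f)<0$ for some continuous convex $f$.*

We first express goodness as positivity, on convex functions, of a signed measure carried by finitely many segments. We then thicken this measure into a step function on a cone.

The polytope is the region between a concave roof and its mirror image. Near the apex of the roof, the boundary term of $\mathcal L_P$ almost cancels the volume term, and the remainder is our step function.

A convex function cannot be concentrated near an interior point, so this is not yet enough. We cut the polytope into conical cells that meet at the apex, and we make $\mathcal L_P$ vanish on the affine functions of each cell. Convex functions can then be tested one cell at a time, and within a cell they can be concentrated at the apex.

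### 3.2 Encoding a polynomial in a linear system

For $1\le i\le k$, let $S_i$ be the operator on $\mathbb Q^r$ that substitutes $n_i+1$ for $n_i$, multiplied by a positive rational so that $\|S_i\|\le\frac12$. For $0\le i\le k$, let $T_i(y)=(y+i)/(k+1)$.

Let $V$ consist of the indices $j$ and the pairs $(i,j)$, where $1\le j\le r$ and $0\le i\le k$. For a family $\psi=(\psi_v)_{v\in V}$ in $L^2[0,1]$, put
$$R_{(i,j)}\psi=\psi_{(i,j)}-\frac{\psi_j\circ T_i}{k+1},\qquad R_j\psi=\psi_j-\sum_{i\ge1}\sum_{j'}(S_i)_{j'j}\,\psi_{(i,j')}.$$
Each of these has the form $R_e\psi=\sum_vc_{ev}\,\psi_v\circ T_{ev}$, with **one** injective affine map $T_{ev}:[0,1]\to[0,1]$ for each $v$.

We consider the following system in unknown functions $(u_e)_{e\in V}$ on $[0,1]$:
$$\sum_e\int u_e\,R_e\psi=\sum_j\theta_j\int\psi_{(0,j)}-\int R_1\psi\qquad\text{for all }\psi.\tag{1}$$
Its right side can be written $\sum_vg_v(\theta)\int\psi_v$, where the $g_v$ are rational affine functions.

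**Lemma 5.** *Let $\|\theta\|\le1$. Up to null sets, (1) has exactly one bounded solution $u^\theta$. The means $\bar u_e=\int u^\theta_e$ are rational affine functions of $\theta$. Moreover, $\theta$ is good if and only if $|u_e^\theta|\le1$ almost everywhere for all $e$.*

*Proof.* Put $F=(u_1+1,u_2,\dots,u_r)$. Comparing coefficients of the $\psi_v$, we see that (1) says
$$u_{(i,j)}=F_j\circ T_i,\qquad F\circ T_0=\theta,\qquad F\circ T_i=S_iF\quad(i\ge1).$$
Thus $F=S_{i_1}\cdots S_{i_l}\theta$ on the interval $T_{i_1}\cdots T_{i_l}T_0[0,1]$, for all $i_1,\dots,i_l\ge1$. These intervals partition $[0,1]$ up to a null set. This gives existence, uniqueness and $\|F\|\le1$.

The bounds $|u_e|\le1$ therefore hold exactly when $F_1\ge0$. On the interval above, $F_1$ is a positive multiple of $\theta(n_1,\dots,n_k)$, where $n_i$ counts the occurrences of $i$ among $i_1,\dots,i_l$. This proves the last claim.

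Finally, $\int F$ solves the invertible rational system $(k+1-\sum_iS_i)\int F=\theta$, and it determines the other means. ∎

### 3.3 Testing the system with convex functions

**Proposition 6.** *There are non-degenerate rational segments $Z_i\subset\mathbb R^m$, finite in number, and rational affine functions $\alpha_i$ such that*
$$\mu_\theta=\sum_i\alpha_i(\theta)\operatorname{Unif}(Z_i)$$
*has total mass zero and the following holds. For $\|\theta\|\le1$, we have $\mu_\theta(f)\ge0$ for all convex $f$ if and only if $\theta$ is good.*

*Proof.* Take a space with basis consisting of a vector $\mathbf n$ and vectors $\mathbf a_v,\mathbf b_v,\mathbf d_v,\mathbf o_v$ for $v\in V$. Put $p_v^\pm(y)=\mathbf a_v+y\mathbf b_v\pm\mathbf d_v$. Let $U_e^\pm$ be the uniform probability on the unit segment of direction $\mathbf n$ centred at $\mathbf o_e\mp\sum_vc_{ev}\mathbf d_v$. The two positive measures
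$$\pi_e^\pm(y)=U_e^\pm+\sum_{v:\,c_{ev}\ne0}|c_{ev}|\,\delta_{p_v^{\pm\operatorname{sgn}c_{ev}}(T_{ev}y)}$$
have the same mass $M_e=1+\sum_v|c_{ev}|$ and the same barycentre
$$m_e(y)=M_e^{-1}\Big(\mathbf o_e+\sum_v|c_{ev}|\,(\mathbf a_v+T_{ev}(y)\,\mathbf b_v)\Big).$$
Define
$$\mu_\theta=\sum_e\int_0^1\Big(\frac{1+u_e^\theta}2\,\pi_e^++\frac{1-u_e^\theta}2\,\pi_e^--M_e\,\delta_{m_e}\Big)dy .$$
This measure has mass zero. Applying (1) to $\psi_v=f\circ p_v^+-f\circ p_v^-$ gives
$$\begin{aligned}\mu_\theta(f)={}&\sum_e\int\Big(\tfrac12(\pi_e^++\pi_e^-)(f)-M_ef(m_e)\Big)dy\\&+\frac12\sum_vg_v\int(f\circ p_v^+-f\circ p_v^-)+\frac12\sum_e\bar u_e\,(U_e^+-U_e^-)(f).\end{aligned}\tag{2}$$
So $\mu_\theta$ has the required form.

- **Suppose that $\theta$ is good.** Then $1\pm u_e^\theta\ge0$, and Jensen's inequality gives $\mu_\theta(f)\ge0$.

- **Suppose that $\theta$ is not good.** Then (1) has no solution in the weakly compact convex set $\{u:|u_e|\le1\}$. By separation in $L^2$, there is $\psi$ with
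$$\sum_vg_v\int\psi_v+\sum_e\int|R_e\psi|<0,\tag{3}$$
and by density we may take $\psi$ smooth. For $\varepsilon>0$ and $\mathbf y\in[0,1]^V$, define a linear form $l_{\mathbf y}$ by
$$\mathbf n\mapsto0,\quad\mathbf a_v\mapsto1-y_v^2,\quad\mathbf b_v\mapsto2y_v,\quad\mathbf d_v\mapsto\varepsilon\psi_v(y_v),\quad\mathbf o_e\mapsto-\varepsilon\Big|\sum_vc_{ev}\psi_v(y_v)\Big|.$$
The convex function $f=\max(0,\sup_{\mathbf y}l_{\mathbf y})$ vanishes on the supports of the $U_e^\pm$. For small $\varepsilon$,
$$f(p_v^\pm(x))=\sup_y\big(1+x^2-(x-y)^2\pm\varepsilon\psi_v(y)\big)=1+x^2\pm\varepsilon\psi_v(x)+O(\varepsilon^2).$$
Choosing $y_v=T_{ev}y$ also gives
$$M_ef(m_e(y))\ge\sum_v|c_{ev}|\big(1+(T_{ev}y)^2\big)-\varepsilon|R_e\psi(y)|.$$
By (2), $\mu_\theta(f)$ is at most $\varepsilon$ times the left side of (3), plus $O(\varepsilon^2)$. This is negative for small $\varepsilon$. ∎

After scaling, we may assume $Z_i\subset[-1,1]^m$. We may also assume $\alpha_i(0)\ne0$, by repeating a segment and splitting its coefficient where necessary.

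### 3.4 Thickening the segments

Let $n=m+2$. Let $O\subset\mathbb R^n$ be the non-negative orthant, and let $\Delta=\{x\in O:\sum_ix_i=1\}$.

**Proposition 7.** *There are rational linear forms $\ell_1^\theta,\dots,\ell_J^\theta$ on $\mathbb R^n$, affine in $\theta$, and a function $W:\{\pm1\}^J\to\mathbb Q\cap[-1,1]$ with the following properties. The first $n$ forms are the coordinates, no $\ell_j^0$ is a multiple of $\sum_ix_i$, and $W=1$ whenever one of the first $n$ signs is negative. For small $\theta$, the step function $w_\theta=W(\operatorname{sgn}\ell_1^\theta,\dots,\operatorname{sgn}\ell_J^\theta)$ satisfies:*

- *(a) If $\theta$ is good, then $\int_\Delta f\,w_\theta\ge0$ for every convex $f\ge0$ on $\Delta$.*
- *(b) If $\theta$ is not good, then $\int_\Delta G^{-n}w_\theta<0$ for some concave PL function $G$ on $\mathbb R^n$ that is positively homogeneous of degree one and positive on $\Delta$.*

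*Proof.* Using barycentric coordinates, identify $\Delta$ with the simplex
$$\Big\{(s,\xi)\in\mathbb R\times\mathbb R^m:\ s\ge0,\ \xi_j\ge-4,\ s+\sum_j\xi_j\le4m+1\Big\},$$
which contains $[0,1]\times[-4,4]^m$.

Complete the edge vector of $Z_i$ to a rational basis of determinant one by vectors $b_2,\dots,b_m$. The tube
$$Z_i(s)=Z_i+\Big\{\sum_{j\ge2}y_jb_j:\ |y_2|\le\tfrac s2|\alpha_i(\theta)|,\ \ |y_j|\le\tfrac s2\text{ for }j\ge3\Big\}$$
has volume $|\alpha_i(\theta)|s^{m-1}$. Fix a rational $s_0\in(0,1)$ such that all tubes lie in $[-2,2]^m$ for $s<s_0$. For such $s$, put
$$w_\theta(s,\cdot)=\sum_i\operatorname{sgn}(\alpha_i(0))\,\mathbf 1_{Z_i(s)}+K\sum_{v\in\{\pm3\}^m}\mathbf 1_{B(v,s/2)},$$
where $K$ is a large integer. Put $w_\theta=0$ on the rest of $\Delta$.

For small $\theta$, this is a fixed function of the signs of finitely many non-constant affine forms, each affine in $\theta$. Homogenize these forms, add the coordinates, divide the function by a large constant, and extend it by $1$ outside $O$. This defines the $\ell_j^\theta$ and $W$. We ignore the division in what follows.

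**(a)** Fix $s<s_0$, and let $A$ be the largest value of $f(s,\cdot)$ on $\{\pm3\}^m$. Then $0\le f(s,\cdot)\le A$ on $[-3,3]^m$, so $f(s,\cdot)$ is $A$-Lipschitz on $[-2,2]^m$. Using this on the tubes, and Jensen's inequality on the small cubes, we get
$$\int f(s,\xi)\,w_\theta(s,\xi)\,d\xi\ge s^{m-1}\mu_\theta(f(s,\cdot))-K'As^m+KAs^m,$$
where $K'$ does not depend on $f$, $s$, $\theta$ or $K$. It suffices to take $K\ge K'$.

**(b)** Take a PL convex $f$ with $\mu_\theta(f)<0$. Let $G$ be the minimum of the linear forms obtained by homogenizing the affine pieces of $1-\varepsilon f(\xi)+s/\tau$. It is positive on $\Delta$ for small $\varepsilon>0$ and all $\tau>0$.

As $s\to0$, the measures $s^{1-m}w_\theta(s,\xi)\,d\xi$ have bounded total variation and converge weakly to $\mu_\theta$. Substituting $s=\tau s'$, dominated convergence gives
$$\lim_{\tau\to0}\tau^{-m}\int_\Delta G^{-n}w_\theta=\int\!\!\int_0^\infty\frac{s'^{\,m-1}\,ds'}{(1-\varepsilon f+s')^{m+2}}\,d\mu_\theta=c\int(1-\varepsilon f)^{-2}\,d\mu_\theta$$
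for some $c>0$. Since $\mu_\theta$ has mass zero, the last integral is $2\varepsilon\mu_\theta(f)+O(\varepsilon^2)$, which is negative for small $\varepsilon$. ∎

### 3.5 A smooth apex

Each sign vector will correspond to one facet through the apex. To make these facets meet smoothly, we give each of them a coordinate of its own.

Let $\mathcal S=\{\pm1\}^J$, and write $z=(x,t)\in\mathbb R^n\times\mathbb R^{\mathcal S}=\mathbb R^N$. For $\nu\in\mathcal S$, put $h_\nu^\theta=\sum_j\nu_j\ell_j^\theta$. Given positive integers $\Lambda$ and $q_\nu$, the **core** is the convex function
$$\varphi_{\rm c}(z)=\max\Big(0,\ \max_\nu\big(\Lambda h_\nu^0(x)+t_\nu/q_\nu\big)\Big).$$
Let $\tilde w(z)=W(\nu)$ where the piece $\nu$ attains the maximum, and $\tilde w(z)=1$ where the piece $0$ does.

Neither $\varphi_{\rm c}$ nor $\tilde w$ depends on $\theta$. The input enters only through the change of coordinates
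$$t_\nu^\theta=t_\nu-\Lambda q_\nu(h_\nu^\theta-h_\nu^0)(x),$$
which tends to the identity as $\theta\to0$. In the new coordinates, the piece $\nu$ reads $\Lambda h_\nu^\theta(x)+t_\nu^\theta/q_\nu$. Comparing $\nu$ with the vector obtained by flipping its $j$-th sign shows:
$$\text{if the piece }\nu\text{ is maximal and }|\ell_j^\theta(x)|>|t^\theta|_1/\Lambda,\text{ then }\nu_j=\operatorname{sgn}\ell_j^\theta(x).\tag{4}$$

The **cells** are the $2^N$ convex polyhedral cones obtained by prescribing the signs of all $t_\nu^\theta$ and all $x_i+|t^\theta|_1$. A cell is **main** if $x_i+|t^\theta|_1\ge0$ on it for every $i$. For $\Lambda\ge2$, (4) gives $\tilde w=1$ almost everywhere on the other cells.

A **slice** of a main cell is a simplex obtained by fixing $t^\theta\ne0$ and the sum $\varrho=\sum_ix_i$.

**Lemma 8.** *There is $a>0$ such that the following holds for all large $\Lambda$, all $q_\nu$, and all small good $\theta$. For every slice $S$ and every convex $f\ge0$ on $S$,*
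$$\int_Sf\,\tilde w\ \ge\ a\,\frac{|t^\theta|_1}{|t^\theta|_1+|\varrho|}\int_Sf .$$

*Proof.* By homogeneity, assume $|t^\theta|_1=1$. Let $S'=\{x\in S:\min_ix_i<-\frac12\}$. Let $S''$ be the part of $S\setminus S'$ where $|\ell_j^\theta|\le1/\Lambda$ for some $j$. By (4),
$$\tilde w\ge w_\theta\mathbf 1_O+\mathbf 1_{S'}-2\cdot\mathbf 1_{S''}\quad\text{on }S.$$
The first term contributes a non-negative amount, by Proposition 7(a).

Fix $e$ with $\sum_ie_i=0$, $\|e\|=1$ and $\ell_j^0(e)\ne0$ for all $j$. Consider a chord of $S$ in direction $e$ that meets $S\setminus S'$. Its two end pieces of length $\frac12$ lie in $S'$. By convexity, every value of $f$ between these pieces is at most twice the integral of $f$ over their union.

The chord has length $O(1+|\varrho|)$, and it meets $S''$ in length $O(1/\Lambda)$. Integrating over all chords gives
$$\int_{S''}f\le O(1/\Lambda)\int_{S'}f,\qquad\int_Sf\le O(1+|\varrho|)\int_{S'}f .$$
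The lemma follows for large $\Lambda$. ∎

## 4 Interlude: exact corrections with rational numbers

We will have to make finitely many moments of a rational polytope vanish exactly. We do so by cutting corners, whose effect is polynomial in their depths. The lemma below is a rational form of the Hilbert–Kamke theorem [8], and its proof uses Hilbert's identity [7].

**Lemma 9.** *Let $\Gamma(\varepsilon)=(\varepsilon^N,\varepsilon^{N+1})$. There are an integer $M$ and a non-empty open set $\Omega\subset\mathbb R^2$ such that every rational point of $\Omega$ equals $\sum_{i=1}^M\Gamma(\varepsilon_i)$ for some rationals $\varepsilon_i\in[1,2]$.*

*Proof.* By a *value* we mean $\Gamma(\varepsilon)$ for a rational $\varepsilon\in[1,2]$.

We first allow signs. The iterated difference of $\Gamma$ at $\frac32$ with steps $h_1,\dots,h_N$ has first coordinate $N!\,h_1\cdots h_N$. With $N+1$ steps, it equals $(0,(N+1)!\,h_1\cdots h_{N+1})$. In each of these two differences, set all steps but the first to $1/(4N)$ and let the first vary. Their sum represents every sufficiently small rational vector as a signed sum of values, with a fixed pattern of signs.

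To remove the signs, it suffices to find a rational vector $\Gamma_0$ and an integer $M_0$ such that $\Gamma_0$ minus any value is a sum of $M_0$ values.

Consider the polynomials of degree at most $N+1$ on the sphere $S^4$. The spherical mean is a rational functional on this space, and it lies in the relative interior of the convex hull of the point evaluations. Rational points are dense in $S^4$, so the mean is a rational convex combination of evaluations at rational points. Clearing denominators gives rational points $v_0,\dots,v_{M_0}\in S^4$, possibly repeated, such that
$$\Gamma_0=\sum_{i=0}^{M_0}\Gamma\Big(\frac{3+\langle v_i,u\rangle}2\Big)$$
does not depend on $u\in S^4$.

By the four-square theorem, every rational in $[-1,1]$ is the first coordinate of a rational point of $S^4$. After a rational reflection, it is therefore $\langle v_0,u\rangle$ for some rational $u\in S^4$. So the term $i=0$ can be any value, as required. ∎

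## 5 Realization by a smooth polytope

We use coordinates $(z,y)\in\mathbb R^N\times\mathbb R$. Given a scale $Y>0$, a symmetric polytope can be written as
$$P=\{(z,y):z\in Q,\ |y|\le YH(z)\}.$$
Given also an integer $q_0$, consider the signed measure
$$\mathfrak m_P=\frac{q_0}2\,\sigma-\frac1{2Y}\,\mathrm{Leb}|_P .$$

If the facet above $z$ has primitive outer normal $(u,q)$, then $\sigma$ projects to $dz/q$ there. We call $\beta(z)=q_0/q$ the **weight** of that facet. For $f$ even in $y$, write $f[z,s]=f(z,Ys)$. Then
$$\mathfrak m_P(f)=\int_Q\Big(\beta(z)\,f[z,H(z)]-\int_0^{H(z)}f[z,s]\,ds\Big)dz+\frac{q_0}2\int_{\text{vertical facets}}f\,d\sigma.\tag{5}$$
In particular, apart from vertical facets, $\mathfrak m_P$ projects to the density $\omega=\beta-H$.

A cell $C$ is **balanced** if $\int_{C\times\mathbb R}f\,d\mathfrak m_P=0$ for all affine $f$. By symmetry, only functions of $z$ need to be checked. If all cells are balanced, then $\mathfrak m_P$ has mass zero, and hence $\mathfrak m_P=\frac{q_0}2\mathcal L_P$.

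### 5.1 Building the roof

The choices below are made in the order given. In this subsection the cells are those of $\theta=0$, which do not depend on $\Lambda$ or the $q_\nu$.

**Step 1: sinks.** For a cell $C$, let $v_C$ and $o_C$ be the volume and barycentre of $C\cap B(0,1)$. Fix $R>0$ such that $B(o_C,3R)$ lies in the interior of this set for every $C$. Then $B(o_C,2R)$ is disjoint from $B(0,R)$.

If $f\ge0$ is convex with $f(o_C)=0$, and $\rho<R/2$, then
$$\sup_{B(o_C,2\rho)}f\le\frac{2\rho}R\sup_{B(o_C,R)}f\le\frac{2\rho}{R(2R)^N}\int_{B(o_C,2R)}f.$$
So we can fix $\rho$ such that all these functions satisfy
$$\sup_{B(o_C,2\rho)}f\le\frac1{8v_C}\int_{B(o_C,2R)}f.\tag{6}$$

In each $B(o_C,\rho)$, choose $N+1$ rational points spanning a simplex with $o_C$ in its interior. We call them **sinks**. Choose them generically: their Euclidean norms are distinct, and the coordinates of each sink have distinct non-zero absolute values.

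For any point $p$, let $A_p(z)=2\langle p,z\rangle-\langle p,p\rangle$. Fix $\rho'<\rho$ such that, for each sink $p$, we have $A_p>0$ and $A_p>A_{p'}$ on $B(p,\rho')$ for all other sinks $p'$. These **sink balls** are disjoint.

**Step 2: weights.** Fix a rational $\delta\in(0,\frac14)$ with $8\delta v_C<(\rho'/2)^N$ for all $C$. Choose an even integer $q_0\ge6$ such that the numbers
$$q_\nu=\frac{q_0}{1+\delta W(\nu)},\qquad q_+=\frac{q_0}{1+\delta}$$
are integers. Let $q_-=3q_0/2$. Facets with $q\in\{q_-,q_-+1\}$ have weight in $[\frac35,\frac23]$.

Choose $\Lambda\ge2$ as in Lemma 8, with all the forms $\Lambda h^0_\nu$ integral. In a roof $y=Y-\varphi_{\rm c}(z)$, the facets have normals $(q_\nu\Lambda h_\nu^0,e_\nu,q_\nu)$ and $(0,0,1)$, where $e_\nu$ is a unit vector of $\mathbb R^{\mathcal S}$. These normals are part of a basis of $\mathbb Z^{N+1}$. The corresponding weights are $1+\delta W(\nu)$ and $q_0$.

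**Step 3: a cap.** The vectors $(e_1,q_-)$, $(e_1,q_-+1)$ and $(e_1+e_j,q_-)$, for $2\le j\le N$, form a basis of $\mathbb Z^{N+1}$. Let $h(\zeta)$ be the maximum of $\langle u,\zeta\rangle/q$ over these vectors $(u,q)$.

With $M$ as in Lemma 9, let $\zeta_i=\frac i{4M}e_1$ for $1\le i\le M$, and define the even convex function
$$\chi(\zeta)=\Lambda_0+\max_{i,\pm}\big(\Lambda'A_{\zeta_i}(\pm\zeta)+h(\pm\zeta-\zeta_i)\big).$$
Take for $\Lambda'$ a large multiple of $4M$. Near each point $\pm\zeta_i$, the graph of $\chi$ is then an integral affine image of the graph of $h$, so it has a smooth vertex there. Next, take $\Lambda_0\in\mathbb N+1/q_+$ so large that the set $U=\{\zeta:\chi(\zeta)>\Lambda_0\|\zeta\|\}$ satisfies $B(0,\frac12)\subset U\subset B(0,2)$.

**Step 4: the roof.** Put
$$\varphi_0(z)=\max\Big\{\varphi_{\rm c}(z),\ \ \Lambda_1(\|z\|-\rho_0),\ \ \max_{p\text{ sink}}\big(\Lambda_2A_p(z)+\Lambda_0\|z-p\|\big),\ \ \Lambda_3(\|z\|-1)\Big\}.$$
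Here $\Lambda_1,\Lambda_3\in\mathbb N+1/q_+$, and $\Lambda_2p$ is integral for every sink $p$. Every non-core facet of $P^0=\{|y|\le Y-\varphi_0(z)\}$ then has weight $1+\delta$. Let $\omega_0=\beta-1+\varphi_0/Y$ be the density associated with $P^0$.

Choose rationals $\rho_0$ small and then $\Lambda_1,\Lambda_2,Y,\Lambda_3$ successively large, so that:

1. $\varphi_0=\varphi_{\rm c}$ near the origin, and $\varphi_0>\varphi_{\rm c}$ outside $B(0,2\rho_0)$. Every slice meeting this ball lies in $B(0,R/2)$.
2. On each sink ball, $\varphi_0=\Lambda_2A_p+\Lambda_0\|z-p\|$.
3. On $B(0,1)$, we have $\varphi_0+\rho'\sup_U|\chi|\le\delta Y$. The base of $P^0$ lies in $B(0,2)$.
4. For each cell, $\int_C(1,z)\,\omega_0\,dz=\sum_{p\in C}m_p\,(1,p)$, where all $m_p>0$ and $\sum_{p\in C}m_p<\frac32\delta v_C$.

To see that the last condition can be met, note that $\omega_0$ is bounded by $q_0$ in absolute value. It equals $\delta+\varphi_0/Y$ on $B(0,1)\setminus B(0,2\rho_0)$, and the base shrinks to $B(0,1)$ as $\Lambda_3\to\infty$. The integral is thus arbitrarily close to $\delta v_C(1,o_C)$, and $o_C$ is interior to the simplex of sinks.

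For large $\Lambda_2$, the affine pieces of the third term of $\varphi_0$ take distinct negative values at the origin. Lower the constants in the pieces of the second and fourth terms slightly, so that this holds for all non-core pieces and the four conditions persist.

A non-smooth face of $P^0$ either lies in $\{y=0\}$, or lies on two facets on the same side of that hyperplane, at least one of them non-core. Consequently:

> $(\ast)$ The non-smooth faces of $P^0$ project into finitely many hyperplanes of $\mathbb R^N$ that miss the origin.

**Step 5: inserting caps.** For parameters $0<\tau_p<\rho'/2$, let
$$\varphi_\tau(z)=\max\Big\{\varphi_0(z),\ \max_p\Big(\Lambda_2A_p(z)+\tau_p\,\chi\big(\tfrac{z-p}{\tau_p}\big)\Big)\Big\}.$$
Let $P^\tau$ and $\omega_\tau$ be the resulting polytope and density. The roof changes only over the sets $p+\tau_pU$, inside the sink balls. Caps of different sizes are homothetic, so the normal fan of $P^\tau$ does not depend on $\tau$.

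On $p+\tau_pU$, the difference $\omega_0-\omega_\tau$ is symmetric about $p$, and it is at least $\frac14$ by Step 2 and condition 3. The cap therefore subtracts $D(\tau_p)\,(1,p)$ from the moments of its cell, where $D$ is continuous, $D(0)=0$ and $D(\tau_p)\ge\tau_p^N/4$.

The vertices of $P^\tau$ above and below the points $p\pm\tau_p\zeta_i$ are smooth. We call them **marked**.

### 5.2 Smoothing and balancing

Apply Lemma 2(1) to $P^\tau$, with parameter $\eta$. Then, for each sink $p$ and each $i\le M$, cut the four corresponding marked vertices at depth $\lambda\varepsilon_{p,i}$, where $\varepsilon_{p,i}\in[1,2]$. No non-smooth face contains a marked vertex, so for small $\lambda$ and $\eta$ the two operations are disjoint. The result is a symmetric Delzant polytope. Its fan $\Sigma$ does not depend on $\tau$, $\eta$, $\lambda$ or the $\varepsilon_{p,i}$.

**Lemma 10.** *For every sufficiently small rational $\lambda>0$, there is a rational $\tau$ with $\sum_{p\in C}D(\tau_p)\le2\delta v_C$ for all $C$, such that the following holds. For every sufficiently small rational $\eta>0$, and then for every sufficiently small $\theta\in\mathbb Q^r$, one can compute rationals $\varepsilon_{p,i}\in[1,2]$ for which all cells of $\theta$ are balanced.*

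*Proof.* The four cuts with indices $p,i$ change the projection of $\mathfrak m_P$ by a measure that is symmetric about $p$. By Lemma 2(2), they subtract $\gamma(\lambda\varepsilon_{p,i})\,(1,p)$ from the moments of the cell, where
$$\gamma(\varepsilon)=\frac{2q_0N}{N!}\,\varepsilon^N-\frac{2}{Y(N+1)!}\,\varepsilon^{N+1}.$$
By Lemma 9, the sum $\sum_i\gamma(\lambda\varepsilon_{p,i})$ attains every rational in some non-empty open interval $I_\lambda$. These intervals shrink to $0$ with $\lambda$.

By the choice of $\delta$ and the intermediate value theorem, there are rationals $\tau_p$ with $m_p-D(\tau_p)\in I_\lambda$. As $\lambda\to0$, they stay in a compact subset of $(0,\rho'/2)$, so the cuts are admissible for small $\lambda$. The bound on $\sum_pD(\tau_p)$ follows from condition 4.

Now write the moments of each cell of $\theta$, after the resolution but before the cuts, as $\sum_pm_p(\theta,\eta)\,(1,p)$. The numbers $m_p(\theta,\eta)$ are computable rationals, and they tend to $m_p-D(\tau_p)$ as $(\theta,\eta)\to0$. So they lie in $I_\lambda$ for small $\eta$ and $\theta$. Exhaustive search then finds $\varepsilon_{p,i}$ with $\sum_i\gamma(\lambda\varepsilon_{p,i})=m_p(\theta,\eta)$. ∎

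This defines $P_\theta$, once $\lambda$, $\tau$ and $\eta$ are fixed. We will require $\lambda$ and $\eta$ to be small in terms of Steps 1–4 and $\Sigma$ only. We also take $\theta$ so small that each ball $B(o_C,2R)$ remains inside its cell, and each slice meeting $B(0,2\rho_0)$ lies in $B(0,R)$.

From now on, $Q$, $H$ and $\beta$ refer to $P_\theta$. We have $H\le1$ on $Q$. For small $\lambda$ and $\eta$, we also have $H\ge\frac12$ on $B(0,1)\subset Q$. Put $\omega_*=\min(\omega_\tau,2q_0H)$.

**Lemma 11.** *There is $a_1>0$, depending only on Steps 1–4, with the following property. If $\theta$ is small and good, $C$ is a cell, and $f\ge0$ is convex on $C\cap Q$ with $f(o_C)=0$, then*
$$\int_{C\cap Q}\omega_*f\ge a_1\int_{C\cap Q}\|z\|\,Hf .$$

*Proof.* Outside $B(0,R)$ we have $\omega_0\ge\delta$, and hence $\omega_*\ge\delta H-(\omega_0-\omega_\tau)$. Within $C$, the function $\omega_0-\omega_\tau\ge0$ is supported in $B(o_C,2\rho)$ and has integral at most $2\delta v_C$. By (6), its integral against $f$ is at most $\frac\delta2\int_{B(o_C,2R)}Hf$. So the part of $C\cap Q$ outside $B(0,R)$ contributes at least $\frac\delta2$ times the integral of $Hf$ over that part.

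Inside $B(0,R)$ we have $\omega_*=\omega_0$. This is at least $\delta\tilde w+\varphi_{\rm c}/Y$ throughout, and at least $\delta+\varphi_{\rm c}/Y$ outside $B(0,2\rho_0)$. On a main cell, apply Lemma 8 to the slices that meet $B(0,2\rho_0)$. On the other cells, use $\tilde w=1$. In both cases, for a fixed $a'>0$,
$$\int_{C\cap B(0,R)}\omega_*f\ge a'\int_{C\cap B(0,R)}\big(|t^\theta|_1+\varphi_{\rm c}\big)f .$$

Finally, $\varphi_{\rm c}\ge0$ and $\varphi_{\rm c}\ge\Lambda\sum_j|\ell_j^\theta(x)|-|t^\theta|_1\ge\|x\|-|t^\theta|_1$. Therefore $|t^\theta|_1+\varphi_{\rm c}\ge\|(x,t^\theta)\|\ge\frac12\|z\|$ for small $\theta$. ∎

### 5.3 Combining the pieces

*Proof of Proposition 4.* All cells are balanced, so $\mathfrak m=\mathfrak m_{P_\theta}$ is a positive multiple of $\mathcal L_{P_\theta}$.

**Suppose that $\theta$ is good.** Let $f$ be continuous and convex. By symmetry, we may assume that $f$ is even in $y$, so that $f[z,s]$ is non-decreasing for $s\ge0$. The boundaries of the cells carry no mass. It thus suffices to show that each cell $C$ contributes a non-negative amount.

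Since $C$ is balanced, we may subtract an affine function of $z$ and assume that $f\ge0$ and $f(o_C,0)=0$. Vertical facets can now be discarded from (5). Put
$$f_0(z)=f[z,0],\qquad\bar f(z)=\frac1H\int_0^Hf[z,s]\,ds,\qquad I(z)=\beta f[z,H]-H\bar f .$$
We must show that $\int_{C\cap Q}I\ge0$. Let $E\subset Q$ be the set over which $P_\theta$ differs from $P^\tau$.

*Outside $E$*, we have $\beta\ge\frac35$ and $\beta-H=\omega_\tau$. Convexity gives $\bar f\le\frac12(f_0+f[z,H])$. Hence
$$I\ge\omega_\tau f_0+\big(\beta-\tfrac H2\big)\big(f[z,H]-f_0\big)\ge\omega_*f_0+\tfrac1{10}H(\bar f-f_0).$$

*On $E$*, we only know that $\beta\ge\beta_{\min}$, where $\beta_{\min}>0$ depends on $\Sigma$. Put $K=2q_0+2$ and $\kappa=\beta_{\min}/K$. Then
$$\omega_*f_0+\tfrac1{10}H(\bar f-f_0)+H\bar f\le KH\bar f .$$
If $H\le\kappa$, the right side is at most $\beta f[z,H]$. In all cases $\bar f\le\kappa f[z,H]+f[z,(1-\kappa)H]$, so the right side is at most $\beta f[z,H]+Kf[z,(1-\kappa)H]$.

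Combining these estimates with Lemma 11 gives
$$\int_{C\cap Q}I\ \ge\ a_2\,\mathcal J-K\int_{C\cap E\cap\{H>\kappa\}}f[z,(1-\kappa)H(z)]\,dz,\qquad\mathcal J=\int_{C\cap Q}\|z\|\,H\bar f,\tag{7}$$
where $a_2=\min(a_1,\frac1{20})$.

It remains to bound the error term in (7). Consider a point at which $f$ is evaluated there. In the coordinates $(z,s)$, it lies at least $\kappa^2$ below the roof, whose slopes belong to a fixed finite set. Since $H(z)>\kappa$, it is also at a fixed distance from the vertical facets when $\eta$ is small. So the polytope contains a ball of fixed radius around each such point. The implied constants below depend only on Steps 1–4 and $\Sigma$.

- *Inside the sink balls*, the point is also at a fixed distance from the boundary of the cell. Jensen's inequality on a small ball bounds the value of $f$ by $O(\mathcal J)$. This part of $E$ has volume $O(\lambda^N+\eta)$, so it contributes $O(\lambda^N+\eta)\,\mathcal J$.

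- *Outside the sink balls*, $E$ lies within distance $O(\eta)$ of the hyperplanes of $(\ast)$. It therefore stays away from the origin, and it meets every ray from the origin in length $O(\eta)$. Fix a ray in $C$, and consider the half-plane spanned by this ray and the vertical axis. This half-plane lies in $C\times\mathbb R$. Jensen's inequality on a small disc in it bounds each value of $f$ in question by a constant times the integral of $\|z\|^NH\bar f$ along the ray. Integrating in polar coordinates, this part contributes $O(\eta)\,\mathcal J$.

For small $\lambda$ and $\eta$, the right side of (7) is thus non-negative.

**Suppose that $\theta$ is not good.** We write $t$ for $t^\theta$. Let $C$ be the main cell on which $t\ge0$, and let $G$ be as in Proposition 7(b). For $b,b'>0$, consider the convex function
$$g(z)=\max\Big(0,\ 1-\frac{G(x)}b-\frac{\sum_\nu t_\nu}{bb'}\Big).$$
On $C$, the point $x$ is within distance $|t|_1$ of $O$. For small $b'$, the support of $g$ in $C$ therefore satisfies $\|x\|=O(b)$ and $|t|_1=O(bb')$.

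Near the origin, the roof is given by the core. There $\omega=(\beta-1)+O(\|z\|)$, where $\beta$ is bounded and homogeneous of degree zero. By (4), $\beta(x,t)-1\to\delta w_\theta(x)$ as $t\to0$, for almost every $x$. Letting $b\to0$ and then $b'\to0$, dominated convergence gives
$$b^{-N}b'^{-|\mathcal S|}\int_Cg\,\omega\ \longrightarrow\ \delta\int_Ow_\theta(x)\int_{t\ge0}\max\big(0,\,1-G(x)-|t|_1\big)\,dt\,dx .$$
Integrating over $t$, and then along the rays of $O$, shows that this limit is a positive multiple of $\int_\Delta G^{-n}w_\theta$. So we can fix $b,b'$ with $\int_{C\times\mathbb R}g\,d\mathfrak m<0$.

To remove the other cells, consider
$$\Phi(z)=\sum_{i=1}^n\Big(\max(|t|_1,-x_i)-\sum_\nu t_\nu\Big).$$
This function is convex, affine on every cell, zero on $C$ and positive outside $C$. The cells are balanced, so $\mathfrak m(\Phi)=0$. As $l\to\infty$, we obtain
$$\mathfrak m\big(\max(g,l\Phi)\big)=\mathfrak m\big(\max(g-l\Phi,0)\big)\ \longrightarrow\ \int_{C\times\mathbb R}g\,d\mathfrak m<0 .$$
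So the convex function $\max(g,l\Phi)$ destabilizes $P_\theta$ for large $l$. ∎

*Proof of Theorem 3.* Let $X$ be the toric variety of $\Sigma$. By Proposition 1, K-instability is semi-decidable: one enumerates the rational PL convex functions. So the problem lies in $\Pi^0_1$.

Conversely, given $a\in\mathbb N$, let $\theta$ be a sufficiently small positive multiple of $D(a,\cdot)^2-1$, where $D$ is the Diophantine polynomial of Section 3. Compute $P_\theta$ and clear denominators. Apart from $\theta$ and the $\varepsilon_{p,i}$, all parameters are finitely many fixed rationals, so this is an algorithm. By Propositions 1 and 4, the resulting polarization is K-semistable exactly when $D(a,\cdot)$ has no zero in $\mathbb N^k$. ∎

### 5.4 Consequences

The affine pieces of a rational PL convex function correspond to the components of the central fibre of its test configuration. Two pieces detect instability on surfaces. Nothing similar holds on $X$.

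**Corollary 12.** *Let $X$ be as in Theorem 3.*

1. *There is no computable function $b$ such that every K-unstable polarization $L$ of $X$ is destabilized by a convex function with at most $b(L)$ affine pieces. This remains true if real coefficients are allowed.*
2. *The K-semistable rational classes in the ample cone of $X$ are not described by a finite Boolean combination of polynomial inequalities with rational coefficients.*

*Proof.* A maximum of $b$ affine functions is affine on the simplices of some triangulation of $P$, whose size is computably bounded in terms of $P$ and $b$. The existence of such a function with $\mathcal L_P(f)<0$ is therefore a first-order sentence over the reals, and it is decidable by Tarski's theorem. A computable bound would thus decide K-semistability on $X$. So would a description as in (2). ∎

The dimension of $X$ is very large, and we have not determined the least dimension in which the problem is undecidable. Moreover, the non-affine function $\Phi$ always has invariant zero, so none of our polarizations is K-polystable. The reduction separates strictly semistable polarizations from unstable ones.
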